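\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Frame sets for smooth compact and completely monotone windows]
{Frame sets for Gabor systems with smooth compactly supported windows and with completely monotone windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the frame sets of two classes of windows. The first consists of all finite and infinite convolution products of dilates of $(1-|t|)_+^2$ with compact support. Such a window $g$ generates a Gabor frame if and only if $\alpha\beta<1$ and $\alpha<|\operatorname{supp}g|$. The class contains splines of arbitrarily high smoothness and $C^\infty$ functions. These appear to be the first continuous compactly supported windows whose frame sets are known.

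The second class is the convex cone of bounded integrable functions that are completely monotone on each side of the origin. Its nonzero members generate frames whenever $\alpha\beta<1$, and an explicit inequality decides the case $\alpha\beta=1$. For both classes we make a square submatrix of the Ron--Shen matrix diagonally dominant by a single deconvolution. Total positivity is not used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a window $g\in L^2(\R)$ and $\alpha,\beta>0$, consider the Gabor system
\[
\G(g;\alpha,\beta)=\{e^{-2\pi im\beta t}g(t-n\alpha):m,n\in\Z\}.
\]
It is a \emph{frame} if there are $A,B>0$ with
$A\|f\|_2^2\le\sum_{h\in\G(g;\alpha,\beta)}|\langle f,h\rangle|^2\le B\|f\|_2^2$
for every $f\in L^2(\R)$. The \emph{frame set} $\F(g)$ consists of the pairs $(\alpha,\beta)\in\R_+^2$ for which this holds. We write $\hat g(\xi)=\int g(t)e^{-2\pi it\xi}dt$.

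Let $w$ be the normalized square of the hat function:
\begin{equation}\label{eq:w}
w(t)=\tfrac32(1-|t|)_+^2,\qquad \hat w(\xi)=W(2\pi\xi),\qquad W(u)=\frac{6(u-\sin u)}{u^3}.
\end{equation}
Put $w_\ell=\ell^{-1}w(\cdot/\ell)$. Our main results are the following two theorems.

\begin{thm}\label{main1}
Let $\ell_1\ge\ell_2\ge\cdots$ be a finite or infinite sequence of positive numbers with $L=\sum_j\ell_j<\infty$, and let $g=w_{\ell_1}*w_{\ell_2}*\cdots$. Then $\operatorname{supp}g=[-L,L]$ and
\[
\F(g)=\{(\alpha,\beta)\in\R_+^2:\ \alpha\beta<1,\ \alpha<2L\}.
\]
\end{thm}

\begin{thm}\label{main2}
Let $\nu_+,\nu_-$ be finite positive measures on $(0,\infty)$, not both zero, with $\int\lambda^{-1}d\nu_\pm(\lambda)<\infty$. Let
\begin{equation}\label{eq:cm}
g(\pm t)=\int e^{-\lambda t}\,d\nu_\pm(\lambda),\qquad t>0.
\end{equation}
Then $\G(g;\alpha,\beta)$ is a frame if and only if one of the following holds:
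\begin{enumerate}
\item[\rm(i)] $\alpha\beta<1$;
\item[\rm(ii)] $\alpha\beta=1$ and $\displaystyle\int\tanh\frac{\alpha\lambda}2\,d(\nu_++\nu_-)(\lambda)<|g(0+)-g(0-)|$.
\end{enumerate}
In particular, $\F(g)=\{\alpha\beta<1\}$ if $g$ is continuous.
\end{thm}

\subsection{Background and examples}

The density theorem gives $\F(g)\subset\{\alpha\beta\le1\}$ for every window \cite{Gbook}. Daubechies \cite{D} conjectured that $\alpha\beta<1$ suffices when $g$ and $\hat g$ are both positive, and Janssen \cite{J96} disproved this. Which windows do have this property is a central question of Gabor analysis \cite{Gmys}.

The property holds for the Gaussian \cite{Ly,SW} and the hyperbolic secant \cite{JS}. After the work in \cite{GS,GRS,Grat}, de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska and Taylor \cite{TP} established it for all continuous integrable totally positive functions. It also holds for the Herglotz functions of Belov, Kulikov and Lyubarskii \cite{BKL}, whose Fourier transforms are one-sided positive sums of exponentials, and for a large class of decreasing windows on a half-line \cite{BK1}. The frame set of the first Hermite function, which omits a sequence of hyperbolas, was found in \cite{FP}.

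Much less is known for compactly supported windows. Dai and Sun \cite{DS} described the frame set of the characteristic function of an interval, and Dai and Zhu \cite{DZ} that of the Haar function. The result of \cite{BK1} includes strictly decreasing windows on an interval. All of these have a jump, and for continuous windows only partial results were available:
\begin{itemize}
\item For each lattice with $\alpha\beta<1$, some window in $C_c^\infty$ generates a frame, but the window depends on the lattice \cite{DGM}.
\item The frame sets of the continuous B-splines omit infinitely many arcs and are not known \cite{LN,Lem}.
\item Belov and Kulikov \cite{BK2} constructed many windows in $C_c^\infty$ that generate frames for all admissible $(\alpha,\beta)$ with $\alpha\beta$ irrational. This is the result closest to Theorem \ref{main1}.
\end{itemize}

To our knowledge, Theorem \ref{main1} gives the first complete frame set of a continuous compactly supported window. Its class is closed under dilation and convolution. A product of $m$ factors is a spline of class $C^{2m-2}$, and an infinite product lies in $C_c^\infty$. For example, both
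\[
(1-|t|)_+^2\qquad\text{and}\qquad w_{1/2}*w_{1/4}*w_{1/8}*\cdots\in C_c^\infty(\R)
\]
have the frame set $\{\alpha\beta<1,\ \alpha<2\}$. Thus squaring the hat function removes all of its nontrivial obstructions. Our results do not settle the B-spline problem itself.

By Bernstein's theorem, \eqref{eq:cm} describes all nonzero bounded integrable $g$ for which $g(t)$ and $g(-t)$ are completely monotone on $(0,\infty)$. Examples are $e^{-|t|^\gamma}$ for $0<\gamma\le1$ and $(1+|t|)^{-s}$ for $s>1$. Taking Fourier transforms gives $\F(g)=\{\alpha\beta<1\}$ for the symmetric stable densities of index at most one, and for all sums $\sum_{j=1}^n a_j/(t^2+\lambda_j^2)$ with $a_j,\lambda_j>0$.

Theorem \ref{main2} extends the Herglotz theorem of \cite{BKL}, which corresponds to $\nu_-=0$, to poles in both half-planes. For even windows of this type, Janssen \cite{J03} had obtained the frame property when $1/(\alpha\beta)$ is an integer greater than one.

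\subsection{Dominant windows}

Call a nonzero function $F:\R\to[0,\infty)$ \emph{unimodal} if it is bounded, integrable, nondecreasing on $(-\infty,0]$ and nonincreasing on $[0,\infty)$. For the windows \eqref{eq:cm} we set $g(0)=\max(g(0+),g(0-))$, so that they are unimodal. The \emph{rows} of $F$ are the sequences
\[
F_t=(F(t-k))_{k\in\Z}\in\ell^1(\Z).
\]
We regard $\ell^1(\Z)$ as a convolution algebra with unit $\delta_0$. The \emph{margin} of a real sequence $\rho\in\ell^1(\Z)$ is
\[
\m(\rho)=\rho(0)-\sum_{k\ne0}|\rho(k)|.
\]
The functional $\m$ is continuous, superadditive and positively homogeneous.

We say that $F$ is \emph{dominant} on a compact interval $J\subset[-1,1]$ if there is a real invertible $P\in\ell^1(\Z)$ such that
\begin{equation}\label{eq:dom}
\inf_{t\in J\setminus\{0\}}\m(F_t*P^{-1})>0.
\end{equation}
The same $P$ must serve for all $t\in J$. The next three propositions supply dominant windows.

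\begin{prop}\label{narrow}
Let $F$ be even, continuous, unimodal and log-concave, and let $s\mapsto F(\sqrt s)$ be convex on $[0,\infty)$. Suppose that
\begin{equation}\label{eq:ratio}
F(1)\le0.264\,F(1/2).
\end{equation}
Then $F$ is dominant on $[-b,b]$ whenever $0<b<1/2$ and $F(b)>0$. Moreover, \eqref{eq:ratio} holds if $\int t^2F\le0.15\int F$.
\end{prop}

\begin{prop}\label{wide}
Let $u_1\ge u_2\ge\cdots$ be a finite or infinite sequence of positive numbers with $\frac32\pi^2\le\sum_ju_j^2<\infty$. Then $F(t)=\prod_jW(2u_jt)$ is unimodal, and it is dominant on $[-b,b]$ for every $0<b<1/2$.
\end{prop}

\begin{prop}\label{cm}
Every window of the form \eqref{eq:cm} is dominant on all compact subintervals of some open interval of length one.
\end{prop}

\subsection{Connection between dominance and Gabor frames}

\begin{thm}\label{crit}
If a unimodal window $F$ is dominant on a compact interval of length $a\in(0,1)$, then $\G(F;a,1)$ is a frame.
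\end{thm}

Dilation and the Fourier transform show that the three systems
\begin{equation}\label{eq:three}
\G(g;\alpha,\beta),\qquad \G(g(\cdot/\beta);\alpha\beta,1),\qquad \G(\hat g(\cdot/\alpha);\alpha\beta,1)
\end{equation}
are frames simultaneously. Since $1/\alpha>\beta$ when $\alpha\beta<1$, the third window is narrow whenever the second is wide. The thresholds in Propositions \ref{narrow} and \ref{wide} are chosen so that one of them always applies to the windows of Theorem \ref{main1}. The same alternative gives a test that uses only four function values.

\begin{cor}\label{test}
Suppose that both $g$ and $\hat g$ are positive, even, continuous, unimodal, log-concave, and convex as functions of $t^2$. If
\[
g(h)\le0.264\,g(h/2)\quad\text{and}\quad\hat g(1/h)\le0.264\,\hat g(1/(2h))
\]
for one $h>0$, then $\F(g)=\{\alpha\beta<1\}$.
\end{cor}

With $h=1$ this recovers the known frame sets of $e^{-\pi t^2}$ and $1/\cosh\pi t$.

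Several ingredients have precedents. Selecting one sample near each integer, in an interval determined by the zero of the Zak transform, is the strategy of \cite{Grat,TP}. There the resulting matrix is inverted with the help of total positivity. Our substitute is a maximum principle, suggested by the averaging identity that Dai and Zhu \cite{DZ} obtain by subtracting two Ron--Shen equations for the Haar window. Contraction arguments for one-sided windows appear in \cite{BKL,BK1}. The passage from $\ell^\infty$ to $\ell^2$ in Section \ref{sec:RS} is a version of Sj\"ostrand's localization argument \cite{Sj}.

\subsection{Organization of the rest of the paper}

Section \ref{sec:main} derives the main results from Propositions \ref{narrow}--\ref{cm} and Theorem \ref{crit}. Theorem \ref{crit} is proved in Section \ref{sec:RS}, Propositions \ref{narrow} and \ref{wide} in Section \ref{sec:even}, and Proposition \ref{cm} in Section \ref{sec:cm}. The appendix contains elementary inequalities for $W$.

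\section{Proof of the main results}\label{sec:main}

Besides the density theorem, we use the Zak transform criterion \cite[Chapter 8]{Gbook}. For unimodal $F$ it says that $\G(F;1,1)$ is a frame if and only if the bounded function
\[
Z(t,z)=\sum_kF(t-k)z^k,\qquad 0<t<1,\ |z|=1,
\]
is essentially bounded away from zero. If $F$ is also even and continuous, then $Z$ is continuous and $Z(1/2,-1)=0$, so the system is not a frame.

\begin{proof}[Proof of Theorem \ref{main1}]
The function $g$ is the density of $\sum_j\ell_jX_j$, where the $X_j$ are independent with density $w$. Its support is $[-L,L]$, and its variance is $\Lambda/10$, where $\Lambda=\sum_j\ell_j^2$. The finite partial products converge uniformly to $g$, because their Fourier transforms converge in $L^1$. Convolution preserves log-concavity, so $g$ is even, continuous and log-concave. Hence it is unimodal and positive on $(-L,L)$.

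Next, $w$ is a one-dimensional marginal of the radially nonincreasing density $3(1-|x|)_+/(2\pi|x|)$ on $\R^3$. A convolution of radially nonincreasing functions is radially nonincreasing, as one sees by reducing to indicator functions of balls. Each finite partial product $g_n$ is therefore the marginal of a density $H_n(|x|)$ with $H_n$ nonincreasing. It follows that
\[
g_n(\sqrt s)=\pi\int_s^\infty H_n(\sqrt y)\,dy
\]
is convex in $s$. Hence so is $g(\sqrt s)$.

\emph{Necessity.} We have seen that a frame requires $\alpha\beta<1$. If $\alpha\ge2L$, the continuous function $\sum_ng(x+n\alpha)^2$ vanishes at $x=L$. This violates \eqref{eq:RS} below, after rescaling, for $c=\delta_0$.

\emph{Sufficiency.} Let $a=\alpha\beta<1$ and $\alpha<2L$. If $\beta^2\Lambda\le3/2$, take $F=g(\cdot/\beta)$. Then $\int t^2F\le0.15\int F$ and $F(a/2)=g(\alpha/2)>0$. By Proposition \ref{narrow}, $F$ is dominant on $[-a/2,a/2]$.

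If $\beta^2\Lambda>3/2$, take
\[
F(t)=\hat g(t/\alpha)=\prod_jW(2u_jt),\qquad u_j=\pi\ell_j/\alpha.
\]
Then $\sum_ju_j^2>\pi^2\beta^2\Lambda>\frac32\pi^2$, so $F$ is dominant on $[-a/2,a/2]$ by Proposition \ref{wide}. In either case Theorem \ref{crit} and \eqref{eq:three} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The class \eqref{eq:cm} is invariant under dilation. Thus Proposition \ref{cm} and Theorem \ref{crit} give a frame whenever $\alpha\beta<1$. It remains to treat $\alpha\beta=1$, and by dilation we may take $\alpha=\beta=1$.

Let $\mu$ be the sum of the image of $\nu_+$ under $\lambda\mapsto e^{-\lambda}$ and the image of $\nu_-$ under $\lambda\mapsto e^{\lambda}$. This is a measure on $(0,\infty)\setminus\{1\}$, and
\begin{equation}\label{eq:mu}
\int\frac{1+x}{|1-x|}\,d\mu(x)=\int\coth\frac\lambda2\,d(\nu_++\nu_-)(\lambda)<\infty.
\end{equation}
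Summing geometric series gives
\[
Z(t,z)=\int\sgn(1-x)\frac{z\,x^t}{z-x}\,d\mu(x),
\]
and this extends continuously to $0\le t\le1$, $|z|=1$. We have $Z(t,1)>0$ and
\[
\operatorname{Im}\Big(\frac{z-1}zZ(t,z)\Big)=\operatorname{Im}z\int\frac{|1-x|\,x^t}{|z-x|^2}\,d\mu(x).
\]
So $Z$ can vanish only at $z=-1$. The function
\begin{equation}\label{eq:D}
D(t):=Z(t,-1)=\int\sgn(1-x)\frac{x^t}{1+x}\,d\mu(x)
\end{equation}
is strictly decreasing on $[0,1]$. With $\Delta=g(0+)-g(0-)$ and $T=\int\tanh(\lambda/2)\,d(\nu_++\nu_-)$, its endpoint values are $D(0)=(\Delta+T)/2$ and $D(1)=(\Delta-T)/2$. Thus $D$ has no zero in $[0,1]$ exactly when $T<|\Delta|$. This is condition (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{test}]
By log-concavity and monotonicity, $g(s)/g(s/2)$ and $\hat g(s)/\hat g(s/2)$ are nonincreasing for $s>0$. Let $\alpha\beta<1$. If $1/\beta\ge h$, then $g(\cdot/\beta)$ satisfies \eqref{eq:ratio}. Otherwise $1/\alpha>\beta>1/h$, and $\hat g(\cdot/\alpha)$ satisfies it. Now apply Proposition \ref{narrow}, Theorem \ref{crit} and \eqref{eq:three}. The necessity of $\alpha\beta<1$ was noted above.
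\end{proof}

\section{The Ron--Shen characterization and dominance}\label{sec:RS}

The characterization of Ron and Shen \cite{RS} (see also \cite[Section 6.3]{Gbook}) states that $\G(F;a,1)$ is a frame if and only if there are $A,B>0$ such that, for almost every $x\in\R$,
\begin{equation}\label{eq:RS}
A\|c\|_2^2\le\sum_{n\in\Z}\Big|\sum_{k\in\Z}c_kF(x+na-k)\Big|^2\le B\|c\|_2^2,\qquad c\in\ell^2(\Z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{crit}]
By unimodality, the matrix in \eqref{eq:RS} has row and column sums bounded independently of $x$. Schur's test gives the upper bound.

Let $J$ and $P$ be as in \eqref{eq:dom}, with $|J|=a$, and let $\gamma>0$ be the infimum there. Fix $x\notin\Z+a\Z$. Each interval $j+J$, $j\in\Z$, contains a point $j+t_j$ of $x+a\Z$, and $t_j\ne0$. These points are distinct because $a<1$. Put
\[
\rho_j=F_{t_j}*P^{-1},\qquad v_j=\sum_lP(l)c_{j+l}.
\]
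Then $\|c\|_2\le\|P^{-1}\|_1\|v\|_2$, and the selected samples are
\[
b_j:=\sum_kc_kF(j+t_j-k)=\sum_k\rho_j(k)v_{j+k}.
\]
It suffices to prove $\|v\|_2\le C\|b\|_2$ with $C$ independent of $x$. We have $\m(\rho_j)\ge\gamma$ and $|\rho_j(k)|\le e(k)$, where $e\in\ell^1$ is the convolution of $(\sup_{|t|\le1}F(t-k))_k$ with $|P^{-1}|$.

Choose an integer $K\ge1$ so large that $\sum_ke(k)\min(1,|k|/K)\le\gamma/6$. Define
\[
\phi_n(j)=(1-|j-n|/K)_+,\qquad M_n=\max_j\phi_n(j)|v_j|.
\]
Then $|v_n|\le M_n$ and $M\in\ell^2$. For each $n$, take an index $j$ with $|j-n|<K$ at which the maximum is attained. Since $\m(\rho_j)\ge\gamma$,
\[
\gamma M_n\le\Big|\sum_k\rho_j(k)\phi_n(j+k)v_{j+k}\Big|
\le|b_j|+\sum_ke(k)\min(1,|k|/K)\,|v_{j+k}|.
\]
The functions $\phi_{n+k-K},\phi_{n+k},\phi_{n+k+K}$ add up to one at $j+k$. Therefore
\[
|v_{j+k}|\le M_{n+k-K}+M_{n+k}+M_{n+k+K}.
\]
Also $|b_j|\le\sum_{|i|<K}|b_{n+i}|$. Taking $\ell^2$ norms in $n$ gives
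$\gamma\|M\|_2\le2K\|b\|_2+\frac\gamma2\|M\|_2$.
Hence $\|v\|_2\le(4K/\gamma)\|b\|_2$.
\end{proof}

\section{Dominant windows I: even windows}\label{sec:even}

\subsection{An estimate for the margin}

Let $F$ be even, continuous and unimodal. The rows $F_{1/2}$ and $F_{-1/2}$ are shifts of one another, so no $P$ gives both a positive margin. We choose $P$ so that both margins are exactly zero, and estimate the gain as $t$ moves inwards. Put
\[
P(k)=\sum_{n\ge0}(-1)^nF(|k|+n+\tfrac12).
\]
Then $0\le P(k)\le F(|k|+\frac12)$ and
\begin{equation}\label{eq:half}
F_{1/2}=(\delta_0+\delta_1)*P,\qquad P(0)\ge F(\tfrac12)-F(\tfrac32).
\end{equation}
When $P(0)>0$, define
\begin{equation}\label{eq:eta}
\begin{aligned}
\eta&=\frac1{P(0)}\sum_{k\ne0}P(k)=\frac2{P(0)}\sum_{n\ge0}F(2n+\tfrac32),\\
\varepsilon&=\frac1{P(0)}\sum_{|k|\ge2}P(k)=\frac2{P(0)}\sum_{n\ge0}F(2n+\tfrac52),
\end{aligned}
\end{equation}
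and $\Theta=(1-\varepsilon)(1-\eta)-\eta^2$. For $0\le t<1/2$, set
\[
d=F(t)-F(1-t),\qquad\tau=\sum_{k\ge1}\big(F(k+t)-F(k+1-t)\big).
\]

\begin{lem}\label{margin}
Suppose that $P(0)>0$, that $\eta<1/2$, and that for every $0\le t<1/2$,
\begin{equation}\label{eq:C}
\tau<\Theta d\qquad\text{and}\qquad\tau<(1-2\eta)d+F(1-t)-F(\tfrac32).
\end{equation}
Then $F$ is dominant on $[-b,b]$ for every $0<b<1/2$. Both inequalities in \eqref{eq:C} follow from $\tau<(1-2\eta)d$.
\end{lem}

\begin{proof}
Normalize $F$ so that $P(0)=1$, and write $P=\delta_0+E$. The sequence $E$ is even and nonnegative, with $E(0)=0$, $\|E\|_1=\eta$ and $e:=E(1)=(\eta-\varepsilon)/2$. By the Neumann series, $P$ is invertible and
\[
\|P^{-1}\|_1\le\frac1{1-\eta},\qquad\|P^{-1}-\delta_0+E\|_1\le\frac{\eta^2}{1-\eta}.
\]
Put $d_0=F(t)-F(\frac12)\ge0$ and $d_1=F(\frac12)-F(1-t)\ge0$, so that $d=d_0+d_1$. By monotonicity,
\[
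F_t-F_{1/2}=d_0\delta_0-d_1\delta_1+T,\qquad\|T\|_1=\tau.
\]
Together with \eqref{eq:half}, this gives
\[
F_t*P^{-1}=\delta_0+\delta_1+(d_0\delta_0-d_1\delta_1)*(\delta_0-E)+R,
\qquad\|R\|_1\le\frac{\eta^2d+\tau}{1-\eta}.
\]
Apart from $R$, the entry at $0$ is $1+d_0+d_1e$, the entry at $1$ is $1-d_1-d_0e$, and the remaining entries have total modulus at most $(\eta-e)d$.

If $1-d_1-d_0e\ge0$, the margin is at least $(1-\varepsilon)d-\|R\|_1$. Hence
\[
(1-\eta)\,\m(F_t*P^{-1})\ge\Theta d-\tau.
\]
Otherwise the margin is at least $2(1-d_1)+(1-\eta)d-\|R\|_1$. By \eqref{eq:half}, we have $1-d_1\ge F(1-t)-F(\frac32)\ge0$. Since $2(1-\eta)\ge1$, it follows that
\[
(1-\eta)\,\m(F_t*P^{-1})\ge(1-2\eta)d+F(1-t)-F(\tfrac32)-\tau.
\]
So the margin is positive for $0\le t<1/2$. It is an even continuous function of $t$, which proves dominance on $[-b,b]$. The last assertion holds because $\varepsilon\le\eta$ implies $\Theta\ge1-2\eta$.
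\end{proof}

\subsection{Proof of Proposition \ref{narrow}}

If $F(1/2)=0$, then $F_t=F(t)\delta_0$ for $|t|\le b$, and \eqref{eq:dom} holds with $P=\delta_0$. Otherwise normalize $F(1/2)=1$ and put $\varrho=0.264$. Log-concavity and \eqref{eq:ratio} give $F((k+1)/2)\le\varrho^k$ for $k\ge0$. By \eqref{eq:half} and \eqref{eq:eta},
\[
\eta\le\frac{2\varrho^2}{(1-\varrho^2)(1-\varrho^4)}<0.151.
\]

The mean rate of decrease of the convex function $F(\sqrt s)$ over an interval does not increase when either endpoint moves to the right. Comparing $[t^2,(1-t)^2]$ with $[\frac14,1]$, we get
\[
d\ge\tfrac43(1-\varrho)(1-2t).
\]
Comparing $[(k+t)^2,(k+1-t)^2]$ with $[k^2,(k+\frac12)^2]$, we get
\[
\tau\le(1-2t)\sum_{k\ge1}\frac{2k+1}{k+\frac14}\big(F(k)-F(k+\tfrac12)\big)\le2.4\,\varrho\,(1-2t).
\]
Thus $\tau/d<0.65<1-2\eta$, and Lemma \ref{margin} applies.

For the last assertion, suppose that \eqref{eq:ratio} fails. Since $e^{-4/3}<0.264$, the log-concave function $h(t)=e^{8t/3}F(t)$ is positive on $[0,1]$ and satisfies $h(1)>h(\frac12)$. So $h$ is nondecreasing on $[0,\frac12]$, and $h\ge h(\frac12)$ on $[\frac12,1]$. With $s_0=\sqrt{0.15}<\frac12$, we obtain $(t^2-s_0^2)(h(t)-h(s_0))\ge0$ on $[0,1]$. Therefore
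\[
\int_0^\infty(t^2-0.15)F(t)\,dt\ge h(s_0)\int_0^1(t^2-0.15)e^{-8t/3}dt
=h(s_0)\,\frac{63-903e^{-8/3}}{1280}.
\]
The right side is positive, because $e^{8/3}>14.39>903/63$. Hence $\int t^2F>0.15\int F$. \qed

\subsection{Proof of Proposition \ref{wide}}

For $u>0$, write
\begin{equation}\label{eq:p}
\kappa(u)=1-\frac{\sin u}u,\qquad W(u)=\frac{6\kappa(u)}{u^2},\qquad
p(u)=-\frac{uW'(u)}{W(u)}=3-\frac{1-\cos u}{\kappa(u)}.
\end{equation}
The following lemma is proved in the appendix.

\begin{lem}\label{elem}
The functions in \eqref{eq:p} have the following properties.
\begin{enumerate}
\item[\rm(i)] $\kappa\le1.25$ on $(0,\infty)$, $\kappa\le1.11$ on $[2\pi,\infty)$, and $\kappa\le1.054$ on $[6\pi,\infty)$. Also, $\kappa\ge0.87$ on $[\pi,\infty)$ and $\kappa\ge1$ on $[\pi,2\pi]$.
\item[\rm(ii)] $p(u)\kappa(u)\ge0.9$ for $u\ge\pi$.
\item[\rm(iii)] $0.95\min(1,u^2/\pi^2)\le p(u)\le\min(3,u^2/9)$ for $u>0$.
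\item[\rm(iv)] $p(u)\le4.1\log\big(W(2u/5)/W(u)\big)$ for $u>0$.
\end{enumerate}
\end{lem}

Put $\Phi(y)=F(y/2)=\prod_jW(u_jy)$. By (iii), the product converges to a positive function, it can be differentiated logarithmically term by term, and
\begin{equation}\label{eq:q}
q(y):=-\frac{y\Phi'(y)}{\Phi(y)}=\sum_jp(u_jy)\ge0.95\min(1,\tfrac32y^2),\qquad y>0.
\end{equation}
Since also $\Phi(y)=O(y^{-2})$, the window $F$ is unimodal. We verify the hypotheses of Lemma \ref{margin}. With $t=(1-r)/2$ and $0<r\le1$, its quantities become
\[
d=\Phi(1-r)-\Phi(1+r),\qquad\tau=\sum_{k=3,5,\dots}\big(\Phi(k-r)-\Phi(k+r)\big)\le\Phi(3-r),
\]
together with $F(1-t)-F(\frac32)=\Phi(1+r)-\Phi(3)$ and
\begin{equation}\label{eq:etaPhi}
\eta\le2\,\frac{\Phi(3)+\Phi(7)+\cdots}{\Phi(1)-\Phi(3)},\qquad
\varepsilon\le2\,\frac{\Phi(5)+\Phi(9)+\cdots}{\Phi(1)-\Phi(3)}.
\end{equation}

\medskip\noindent\emph{Step 1: two general estimates.}
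First we show that
\begin{equation}\label{eq:d}
d\ge1.8\,r\,\Phi(1),\qquad0<r\le\tfrac12.
\end{equation}
The function $\min(1/y,3y/2)$ is at least one on $[\frac23,1]$ and at most one on $[\frac12,\frac23]$. Its integral over $[\frac12,1]$ is $\frac5{16}+\frac12\log\frac32>\frac12$. Hence its integral over $[1-r,1]$ is at least $r$. By \eqref{eq:q} and Bernoulli's inequality,
\[
\frac d{\Phi(1)}\ge e^{0.95r}-(1+r)^{-0.95}\ge0.95\,r\Big(1+0.475r+\frac1{1+r}\Big).
\]
Since $0.475r+1/(1+r)\ge2\sqrt{0.475}-0.475>0.9$, we obtain \eqref{eq:d}.

Second, let $V$ be any subproduct of $\Phi$, and let $y\ge5/2$. Since $2y/5\ge1$ and $W$ decreases, Lemma \ref{elem}(iv) gives
\begin{equation}\label{eq:X}
-\frac{yV'(y)}{V(y)}\le4.1\,X,\qquad X=\log\frac{V(1)}{V(y)}\ge0.
\end{equation}

\medskip\noindent\emph{Step 2: estimates according to the size of $u_1$.}
We claim that there is $N>0$ such that
\begin{gather}
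-\Phi'(y)\le KNy^{-3}\quad(y\ge\tfrac52),\qquad\Phi(\tfrac52)+\Phi(3)\le\Phi(\tfrac32),\label{eq:s1}\\
d\ge1.8\,rN\quad(r\le\tfrac12),\qquad d\ge BN\quad(r\ge\tfrac12),\label{eq:s2}
\end{gather}
with the following constants and bounds:
\[
\begin{array}{c|ccccccc}
&\eta\le&\varepsilon\le&\Theta\ge&K&B&\Phi(2)/N\le&\Phi(3)/N\le\\\hline
u_1\ge2\pi&0.446&0.211&0.238&3.5&1.6&0.278&0.124\\
\pi\le u_1\le2\pi&0.403&0.190&0.321&3.5&0.9&0.278&0.124\\
u_1\le\pi&0.266&0.070&0.611&9.1&0.9&0.380&0.105
\end{array}
\]
The bounds for $\Theta$ follow from those for $\eta$ and $\varepsilon$. As $d$ increases with $r$, the second inequality in \eqref{eq:s2} need only be checked at $r=1/2$. In \eqref{eq:etaPhi} we use
\[
\sum_{k=3,7,\dots}k^{-2}<0.159,\quad\sum_{k=5,9,\dots}k^{-2}<0.075,\quad
\sum_{k=3,7,\dots}k^{-3}<0.042,\quad\sum_{k=5,9,\dots}k^{-3}<0.011.
\]

Suppose first that $u_1\ge\pi$. Put $V(y)=\prod_{j\ge2}W(u_jy)$ and $N=6V(1)/u_1^2$. Then
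\[
\Phi(y)=Ny^{-2}\kappa(u_1y)\,V(y)/V(1).
\]
Lemma \ref{elem}(i) gives $\Phi(y)\le1.11Ny^{-2}$ for $y\ge2$, and
\[
\frac{\Phi(\frac52)+\Phi(3)}{\Phi(\frac32)}\le\frac{1.11}{0.87}\Big(\frac9{25}+\frac14\Big)<1.
\]
For $y\ge5/2$, the bound $p\le3$ and \eqref{eq:X} give
\[
-\Phi'(y)\le1.11Ny^{-3}(3+4.1X)e^{-X}\le3.5Ny^{-3},
\]
because $(3+4.1X)e^{-X}\le4.1e^{-11/41}<3.14$. This proves \eqref{eq:s1} and the last two columns of the table when $u_1\ge\pi$.

\emph{Case 1: $u_1\ge2\pi$.} Here $\Phi(1)\ge0.87N$, and $\Phi(k)\le1.054Nk^{-2}$ for $k\ge3$. The bounds for $\eta$ and $\varepsilon$ follow from \eqref{eq:etaPhi}. If $r\le1/2$, then $u_1(1-r)\ge\pi$. Since $V$ is nonincreasing, Lemma \ref{elem}(ii) yields
\[
d\ge V(1)\big(W(u_1(1-r))-W(u_1(1+r))\big)\ge0.9N\int_{1-r}^{1+r}\frac{dy}{y^3}=\frac{1.8\,rN}{(1-r^2)^2}.
\]
This gives \eqref{eq:s2} with $B=1.6$.

\emph{Case 2: $\pi\le u_1\le2\pi$.} Here $\Phi(1)\ge N$, and $\Phi(k)\le1.11Nk^{-2}$ for $k\ge3$. Now \eqref{eq:etaPhi} gives the bounds for $\eta$ and $\varepsilon$, and \eqref{eq:d} gives \eqref{eq:s2}.

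\emph{Case 3: $u_1\le\pi$.} Take $N=\Phi(1)$, so that \eqref{eq:s2} follows from \eqref{eq:d}. For $y\ge1$, Lemma \ref{elem}(iii) gives $q(y)\ge0.95\sum_ju_j^2/\pi^2\ge1.425$. Consequently,
\[
\frac{\Phi(2)}N\le2^{-1.425}<0.38,\qquad\frac{\Phi(\frac52)+\Phi(3)}{\Phi(\frac32)}\le0.6^{1.425}+0.5^{1.425}<1.
\]
We next show that, for $0<u\le\pi$, $s=u^2/\pi^2$ and $y\ge5/2$,
\begin{equation}\label{eq:small}
\log\frac{W(u)}{W(uy)}\ge s\log\frac{y^2}2.
\end{equation}
If $uy\le\pi$, the left side is at least $0.475s(y^2-1)$ by Lemma \ref{elem}(iii), which suffices. Otherwise $y^{-2}\le s\le1$. Parts (iii) and (i) give $W(u)\ge e^{-u^2/18}$ and $W(uy)\le7.5(uy)^{-2}$. So the left side of \eqref{eq:small} minus the right side is at least
\[
\log(sy^2)+0.274-0.55s-s\log(y^2/2).
\]
This expression is concave in $s$ and positive at $s=1$. At $s=y^{-2}$ it equals $0.274-y^{-2}(0.55+\log(y^2/2))$. The subtracted term decreases for $y\ge5/2$ and is less than $0.271$ at $y=5/2$. This proves \eqref{eq:small}.

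Summing \eqref{eq:small} over $j$, we find for $y\ge5/2$ that
\[
X=\log\frac N{\Phi(y)}\ge3\log\frac y{\sqrt2}>1,\qquad\text{so}\qquad\Phi(y)\le2\sqrt2\,Ny^{-3}.
\]
This gives the bounds for $\Phi(3)$, $\eta$ and $\varepsilon$. Since $Xe^{-X}$ decreases for $X\ge1$, estimate \eqref{eq:X} with $V=\Phi$ gives
\[
-\Phi'(y)\le\frac{4.1NXe^{-X}}y\le\frac{24.6N}{y^3}\cdot\frac{\log(y/\sqrt2)}{y/\sqrt2}\le\frac{24.6N}{e\,y^3}<\frac{9.1N}{y^3}.
\]
The claim is proved.

\medskip\noindent\emph{Step 3: verification of \eqref{eq:C}.}
Every row of the table satisfies $\eta<1/2$ and
\begin{equation}\label{eq:table}
0.11K<1.8\,\Theta,\qquad\Phi(2)<\Theta BN,\qquad\Phi(3)<(1-2\eta)BN.
\end{equation}
Let $r\le1/2$. Using $\sum_{k=3,5,\dots}k^{-3}=\frac78\zeta(3)-1<0.0519$, we obtain
\[
\tau\le KN\sum_{k=3,5,\dots}\frac{2rk}{(k^2-r^2)^2}\le2\Big(\frac{36}{35}\Big)^2(0.0519)\,KNr<0.11\,KNr<\Theta d.
\]
Also $\tau\le\Phi(\frac52)\le\Phi(1+r)-\Phi(3)$ by \eqref{eq:s1}. Thus \eqref{eq:C} holds.

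Let $r\ge1/2$. Then $\tau\le\Phi(2)<\Theta d$ by \eqref{eq:s2} and \eqref{eq:table}. Moreover $\tau\le\Phi(2)\le\Phi(1+r)$ and $\Phi(3)<(1-2\eta)d$. So \eqref{eq:C} holds again, and Lemma \ref{margin} completes the proof. \qed

\section{Dominant windows II: completely monotone windows}\label{sec:cm}

A window of the form \eqref{eq:cm} may decay arbitrarily slowly, so the Neumann series of Section \ref{sec:even} is not available. Instead we write its rows as positive mixtures of rows whose deconvolutions can be computed exactly.

The \emph{symbol} of $\rho\in\ell^1(\Z)$ is $\rho^\sharp(z)=\sum_k\rho(k)z^k$, $|z|=1$. For $x\in(0,\infty)\setminus\{1\}$, define the nonnegative sequence
\[
e_x(k)=\begin{cases}x^{-k}\chi_{\{k\le0\}},&x<1,\\ x^{-k}\chi_{\{k\ge1\}},&x>1.\end{cases}
\]
Then $e_x^\sharp(z)=\sgn(1-x)\,z/(z-x)$ and $\|e_x\|_1=1/|1-x|$.

\begin{lem}\label{key}
Let $\omega$ be a nonzero finite positive measure on $(0,\infty)\setminus\{1\}$ with $\int|1-x|^{-1}d\omega<\infty$ and $\omega((0,1))\ge\omega((1,\infty))$. For $\sigma>0$, put
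\[
P=\int e_x\,d\omega(x),\qquad E_\sigma=\int\frac{1+x}{\sigma+x}\,e_x\,d\omega(x).
\]
Then $P$ is invertible in $\ell^1(\Z)$, and $\m(E_\sigma*P^{-1})\ge2/(1+\sigma)^2$.
\end{lem}

\begin{proof}
For $|z|=1$,
\[
2\operatorname{Re}P^\sharp(z)=\omega((0,1))-\omega((1,\infty))+\int\frac{|1-x^2|}{|z-x|^2}\,d\omega(x)>0.
\]
Wiener's lemma shows that $P$ is invertible.

Fix $\sigma$. We can approximate $P$ and $E_\sigma$ simultaneously in $\ell^1$ by replacing $\omega$ with finitely supported measures that have the same mass on each side of $1$. Adding an atom of fixed mass at a large point $x$ changes $P$ and $E_\sigma$ by $O(1/x)$. Inversion and $\m$ are continuous. We may therefore assume that $\omega$ is finitely supported and that $\omega((0,1))=\omega((1,\infty))$.

Consider the rational functions
\[
C(z)=\int\frac{\sgn(1-x)}{z-x}\,d\omega(x),\qquad S(z)=\int\frac{|1-x|}{z-x}\,d\omega(x).
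\]
Then $P^\sharp(z)=zC(z)$, and equality of the two masses gives $(1-z)C(z)=S(z)$.

The zeros of $S$ are simple and interlace its poles, so they are positive. We have $S'<0$ at each zero, $S(0)<0$, and $\lim_{z\to\infty}zS(z)>0$. Thus $1/(zS(z))$ has a positive limit at infinity, and its poles are simple, lie in $[0,\infty)$ and have negative residues. (This is the rational case of the duality between Stieltjes and complete Bernstein functions \cite{SSV}.) Multiplying its partial fraction expansion by $z(1-z)$ gives a finite sum
\begin{equation}\label{eq:V}
V(z):=\frac1{C(z)}=\sum_{\zeta\in[0,\infty]}c_\zeta V_\zeta(z),\qquad c_\zeta\ge0,
\end{equation}
where
\[
V_\zeta(z)=\frac{z(z-1)}{z-\zeta}\quad(\zeta<\infty),\qquad V_\infty(z)=z(1-z).
\]

From $(1+x)/(\sigma+x)=1+(1-\sigma)/(\sigma+x)$ and partial fractions in $x$, we get
\[
E_\sigma^\sharp(z)=zC(z)+(1-\sigma)\,z\,\frac{C(z)-C(-\sigma)}{z+\sigma}.
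\]
Hence, as rational functions,
\[
\frac{E_\sigma^\sharp(z)}{P^\sharp(z)}=1+\frac{1-\sigma}{z+\sigma}\Big(1-\frac{V(z)}{V(-\sigma)}\Big).
\]
Every $V_\zeta(-\sigma)$ is negative. By \eqref{eq:V}, this quotient is therefore a convex combination of the functions
\begin{equation}\label{eq:atom}
1+\frac{1-\sigma}{z+\sigma}\Big(1-\frac{V_\zeta(z)}{V_\zeta(-\sigma)}\Big)
=\frac{2\sigma+(1-\sigma)Q_\zeta(z)}{\sigma(1+\sigma)},
\end{equation}
where $Q_\zeta(z)=\zeta(z-1)/(z-\zeta)$ and $Q_\infty(z)=1-z$. For finite $\zeta$, equality in \eqref{eq:atom} follows from
\[
\sigma(1+\sigma)(z-\zeta)+(\sigma+\zeta)z(z-1)=(z+\sigma)\big(\sigma(z-\zeta)+\zeta(z-1)\big),
\]
and the case $\zeta=\infty$ follows by taking a limit.

On the unit circle we have $Q_1=1$ and
\[
Q_\zeta=\zeta-\zeta(1-\zeta)\sum_{k\ge1}\zeta^{k-1}z^{-k}\quad(\zeta<1),\qquad
Q_\zeta=1-(1-\zeta^{-1})\sum_{k\ge1}\zeta^{1-k}z^k\quad(1<\zeta<\infty).
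\]
For every $\zeta\in[0,\infty]$, the constant coefficient of $Q_\zeta$ thus lies in $[0,1]$ and is at least the total modulus of the other coefficients. So the sequence with symbol $2\sigma+(1-\sigma)Q_\zeta$ has margin at least $2\sigma$ if $\sigma\le1$, and at least $2\sigma-2(\sigma-1)=2$ if $\sigma\ge1$. By superadditivity,
\[
\m(E_\sigma*P^{-1})\ge\frac{2\min(\sigma,1)}{\sigma(1+\sigma)}\ge\frac2{(1+\sigma)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cm}]
Let $F$ be a window of the form \eqref{eq:cm}, with $\mu$ and $D$ as in \eqref{eq:mu} and \eqref{eq:D}. Then
\[
F_t=\int x^te_x\,d\mu(x),\qquad0<t<1.
\]
Suppose that $0<t_0\le1$ and $D(t_0)\ge0$. The measure $d\omega=x^{t_0}(1+x)^{-1}d\mu$ satisfies the hypotheses of Lemma \ref{key}. Let $P$ and $E_\sigma$ be the associated sequences.

For $0<t<t_0$, put $\theta=t_0-t\in(0,1)$. The formula
$x^{-\theta}=\frac{\sin\pi\theta}\pi\int_0^\infty\sigma^{-\theta}(\sigma+x)^{-1}d\sigma$
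gives
\[
F_t=\frac{\sin\pi\theta}\pi\int_0^\infty\sigma^{-\theta}E_\sigma\,d\sigma.
\]
All entries are nonnegative, so this integral converges absolutely in $\ell^1$ by Tonelli's theorem. Lemma \ref{key} now yields
\begin{equation}\label{eq:lin}
\m(F_t*P^{-1})\ge\frac{\sin\pi\theta}\pi\int_0^\infty\frac{2\sigma^{-\theta}}{(1+\sigma)^2}\,d\sigma=2(t_0-t),\qquad0<t<t_0.
\end{equation}

We also use the reflected window $\widetilde F(t)=F(-t)$. It has the form \eqref{eq:cm}, its function \eqref{eq:D} is $\widetilde D(t)=-D(1-t)$, and $F_{-t}(k)=\widetilde F_t(-k)$. There are three cases.

\emph{Case 1: $D(1)\ge0$.} By \eqref{eq:lin} with $t_0=1$, the window $F$ is dominant on the compact subintervals of $(0,1)$.

\emph{Case 2: $D(0)\le0$.} Case 1 applies to $\widetilde F$. Hence $F$ is dominant on the compact subintervals of $(-1,0)$.

\emph{Case 3: $D(t_0)=0$ for some $t_0\in(0,1)$.} Apply \eqref{eq:lin} to $F$ at $t_0$ and to $\widetilde F$ at $1-t_0$. Call the resulting sequences $P$ and $\widetilde P$. Since $\int\sgn(1-x)\,d\omega=D(t_0)=0$,
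\[
F_{t_0}^\sharp(z)=z\int\sgn(1-x)\frac{1+x}{z-x}\,d\omega(x)=(1+z)P^\sharp(z).
\]
In the same way,
\[
(1+z)\widetilde P^\sharp(z)=\widetilde F_{1-t_0}^\sharp(z)=zF_{t_0}^\sharp(1/z)=(1+z)P^\sharp(1/z).
\]
Thus $\widetilde P(k)=P(-k)$, and
\[
\m(F_{-t}*P^{-1})=\m(\widetilde F_t*\widetilde P^{-1})\ge2(1-t_0-t),\qquad0<t<1-t_0.
\]
Together with \eqref{eq:lin}, this shows that $F$ is dominant on every compact subinterval of $(t_0-1,t_0)$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{elem}}

(i) We have $\kappa(u)\le1+1/u$ everywhere, and $\kappa\le1$ on $(0,\pi]\cup[2\pi,3\pi]$. On $[\pi,4]$ we have $-\sin u\le u-\pi\le u/4$. These facts give the three upper bounds.

Clearly $\kappa\ge1$ on $[\pi,2\pi]$. On $[2\pi,7.7]$ the function $u\cos u-\sin u$ decreases, and it is positive at $7.7$. So $\sin u/u$ increases there. Hence $\sin u/u\le1/7.7<0.13$ for all $u\ge\pi$.

(ii) By \eqref{eq:p}, $p\kappa=2+\cos u-3\sin u/u$. On $[\pi,2\pi]$ we have $\sin u\le0$, and on $[2\pi,5\pi/2]$ we have $\cos u\ge0$. On both intervals, therefore, $p\kappa\ge1$. For $u\ge5\pi/2$,
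\[
p\kappa\ge2-\sqrt{1+9/u^2}>0.9.
\]

(iii) The bound $p\le3$ is immediate from \eqref{eq:p}. For $u\ge\pi$, the function
\[
(p-0.95)\kappa=1.05+\cos u-2.05\,\frac{\sin u}u
\]
is positive, by the same division into three intervals as in (ii). It remains to prove $p\ge u^2/10$ for $u\le\pi$, which suffices since $0.95/\pi^2<1/10$, and $p\le u^2/9$ for $u^2\le27$. For any constant $c$,
\[
(u-\sin u)\big(u^2-c\,p(u)\big)=\sum_{k\ge2}(-1)^k\,\frac{2k(2k+1)-c(2k-2)}{(2k+1)!}\,u^{2k+1}.
\]

For $c=10$, the numerators are $2(k-2)(2k-5)$. The first nonzero term is negative, and the nonzero terms alternate and decrease in modulus when $u\le\pi$. The sum is thus negative, as required.

For $c=9$, the numerators are $4(k-2)^2+2$. If $s=u^2\le27$, the terms decrease in modulus from $k=4$ on. So the sum is at least
\[
\frac{u^5}{60}\Big(1-\frac s{14}+\frac{s^2}{336}-\frac{19s^3}{332640}\Big).
\]
The cubic is decreasing, since its derivative has negative discriminant. Its value at $s=27$ exceeds $0.11$. This proves (iii).

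(iv) Put $x=u/\pi$ and $I(x)=\int_{2/5}^1\min(1,x^2s^2)\,ds/s$. By (iii),
\[
\log\frac{W(2u/5)}{W(u)}\ge0.95\,I(x),\qquad p(u)\le\min(3,1.1x^2).
\]
The function $I(x)$ is nondecreasing and $I(x)/x^2$ is nonincreasing. Hence $\min(3,1.1x^2)/I(x)$ is largest at $x^2=30/11$, where
\[
I(x)=\frac{31}{110}+\frac12\log\frac{30}{11}>0.78.
\]
Since $3/(0.95\cdot0.78)<4.1$, assertion (iv) follows. \qed

\end{document}
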